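\documentclass[11pt]{article}
\usepackage{amsmath, amssymb}

\title{The resolution property fails for algebraic spaces with quotient singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\text{\bf Z}}
\def\Q{\text{\bf Q}}
\def\R{\text{\bf R}}
\def\C{\text{\bf C}}
\def\P{\text{\bf P}}
\def\G{{\cal G}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}
\def\arrow{\rightarrow}
\def\qed{\ QED \vspace{0.15in}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\maketitle

{\bf Abstract. }We construct a smooth proper algebraic space over $\C$
whose symmetric square carries a coherent sheaf that is not a quotient
of any vector bundle. Thus Totaro's question on the resolution property
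has a negative answer already for the quotient of a smooth space
by an involution. The same symmetric square embeds in no complex manifold,
and an open subspace of it has a torsion cohomological Brauer class
which is not represented by an Azumaya algebra.
(Mathematics Subject Classification: Primary 14A20, Secondary 14F22, 14J60.)

\section{Introduction}

A noetherian algebraic space or stack has the {\it resolution property}
if each of its coherent sheaves receives a surjection from a vector bundle.
Totaro related this property to global quotient presentations, and asked
whether it holds whenever the stabilizers are quasi-finite and the diagonal
is affine (\cite{Totaro}, Question 1). In particular, the question
covers all separated algebraic spaces of finite type over a field.

There is good reason to expect a positive answer when the singularities
are mild. A separated $\Q$-factorial noetherian {\it scheme} has an ample
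family of line bundles (\cite{BS}, 1.3), so every separated variety with
quotient singularities has the resolution property. By \cite{Totaro},
Theorem 1.2, so does any orbifold having such a variety as its coarse space.
We show that for algebraic spaces the property is lost even when the only
singularities are quotients by $\pm 1$.
Write $\Sym^2S$ for the algebraic space obtained by dividing $S\times S$
by the exchange of the factors.

\begin{theorem}
\label{main}
There is a smooth proper connected algebraic space $S$ of dimension $11$
over $\C$, and a smooth closed point $x$ of $X=\Sym^2S$, with the following
properties.

(1) The ideal sheaf of $x$ is not a quotient of a vector bundle on $X$.
In particular, $X$ does not have the resolution property.

(2) The skyscraper sheaf at $x$, which is a perfect complex, is not
quasi-isomorphic to a bounded complex of vector bundles on $X$.

(3) There is no injective holomorphic map from $X$ to a complex manifold.
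In particular, $X$ does not embed in a smooth algebraic space.
\end{theorem}

The same example bears on Grothendieck's question whether torsion classes
in $H^2_{\text{et}}(-,G_m)$ come from Azumaya algebras
\cite{Grothendieck}.

\begin{theorem}
\label{brauer}
The space $X$ has a dense open subspace $X^0$ with an element of order $2$
in $H^2_{\text{\rm et}}(X^0,G_m)$ which is not the class of an Azumaya algebra.
There is a $\mu_2$-gerbe over $X^0$, hence a separated Deligne-Mumford stack,
which is not the quotient stack of an algebraic space by a linear
algebraic group.
\end{theorem}

Near each singular point, $X$ is etale locally isomorphic to
$A^{11}\times (A^{11}/\pm 1)$. So $X$ has terminal singularities,
it is a rational homology manifold, and twice any Weil divisor on any
etale chart is Cartier.

Both theorems come from one fact. There is a nonconstant morphism
to $X^0$ from a smooth projective threefold $M$ under which every vector
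bundle pulls back to a trivial bundle. The proof has three steps.
In section \ref{quintic} we flop six lines on a quintic threefold.
On the resulting threefold a form of Bogomolov's inequality holds for
{\it all} vector bundles, semistable or not, and a bundle with $\ch_2=0$
is trivial. In section \ref{square} we find a relation among the K\"unneth
components of the Chern character of any holomorphic bundle on a symmetric
square. It expresses $\ch_2$ in terms of cohomology of degree 2.
In section \ref{space} we map the flopped quintic to a smooth separated
algebraic space with no rational cohomology in degree 2.

{\bf Remarks. }(1)
The obstruction appears when we pass from the orbifold to its coarse space.
We will have $X^0=\Sym^2S^0$ for an open subspace $S^0$ of $S$, and
$S^0$ carries a rank 2 bundle $V$ whose pullback to $M$ is nontrivial
(see the end of section \ref{space}). The sum of the two pullbacks of $V$
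to $S^0\times S^0$ is a vector bundle on the quotient stack
$[(S^0\times S^0)/(\Z/2)]$ which is again nontrivial on $M$.

(2) The resolution property is inherited by the source of a finite morphism.
Hence it also fails for $\Sym^n(S\times \P^k)$ for all $n\geq 2$ and
$k\geq 0$.

Our argument says nothing about schemes or about smooth algebraic spaces.
It also leaves the following problems open.

{\bf Question 1. }Does a separated algebraic space of finite type over $\C$
have the resolution property if its strictly henselian local rings are factorial?

{\bf Question 2. }Can the symmetric square of a smooth proper algebraic
space fail to have the resolution property in characteristic $p>0$?
The relation in section \ref{square} then holds only modulo $p$.

\tableofcontents

\section{Earlier work}
\label{history}

Totaro proved that a normal noetherian stack with affine stabilizers has the
resolution property exactly when it is the quotient of a quasi-affine
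scheme by $GL(n)$ (\cite{Totaro}, Theorem 1.1). Gross removed the normality
and noetherian hypotheses \cite{Grosstensor}. So Theorem \ref{main} also
says that $X$ is not the quotient of a quasi-affine scheme by a free action
of $GL(n)$.

In the absence of enough line bundles, the property was established
for normal separated surfaces by Schr\"oer and Vezzosi \cite{SV}, for
non-normal ones by Gross \cite{Grosssurface}, and for two-dimensional
algebraic spaces by Mathur \cite{Mathur}. Mathur and Schr\"oer proved
that, under mild hypotheses, it holds away from codimension three \cite{MS}.
In the other direction, Payne found complete toric threefolds with no
nontrivial equivariant bundles of small rank \cite{Payne}. The survey of
Alper and Halpern-Leistner \cite{AHL} lists as open both the resolution
property for stacks with finite diagonal and the existence of a separated
Deligne-Mumford stack which is not a global quotient.

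Gabber answered Grothendieck's question positively for schemes with an ample
line bundle \cite{deJong}. Edidin, Hassett, Kresch, and Vistoli
showed that a class comes from an Azumaya algebra exactly when its gerbe
is a quotient stack, and they gave a non-separated counterexample \cite{EHKV}.

Several ideas below are borrowed. Voisin disproved the resolution property
for compact K\"ahler manifolds by showing that the vanishing of Chern
classes forces all bundles on certain complex tori to be flat
\cite{Voisin}, and our argument has the same outline. Flopping curves on a
Calabi-Yau threefold of Picard number 1 is a familiar source of
non-projective Moishezon manifolds (\cite{Kollarflops}, \cite{Oguiso}).
The fact that Chern classes on a singular variety obey conditions
beyond being Hodge classes appears, for divisors, in the work of
Barbieri-Viale and Srinivas \cite{BVS}. Killing a divisor class by an
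involution goes back to Hironaka's example (\cite{Knutson}, pp.~15--17),
and we carry it out using the description of flips as quotients by $G_m$,
as in Thaddeus \cite{Thaddeus}.

From now on we work over $\C$. Cohomology with constant coefficients refers
to the classical topology.

\section{Vector bundles on a flopped quintic}
\label{quintic}

A general quintic threefold $Y\subset \P^4$ contains 2875 lines. They are
pairwise disjoint and have normal bundle $O(-1)\oplus O(-1)$
(\cite{Katz}, \cite{JK}). Fix such a quintic and six of its lines
$\ell_1,\ldots,\ell_6$. What matters is that the number of lines exceeds
the degree of $Y$.

Let $M$ be the blow-up of $Y$ along these six lines. It is a smooth
projective threefold, and it is simply connected by the Lefschetz theorem.
Each exceptional divisor $G_j$ is isomorphic to $\P^1\times\P^1$, with normal
bundle $O(-1,-1)$. We call the fibers of $G_j\arrow \ell_j$
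{\it vertical curves}, and the members of the other ruling of $G_j$
{\it horizontal curves}. Contracting the horizontal curves produces the flop
$Y^+$ of $Y$. So a bundle pulled back from $Y^+$ is trivial on every
horizontal curve.

\begin{proposition}
\label{rigid}
There is an ample $\Q$-divisor $H$ on $M$ with the following property.
Let $E$ be a vector bundle on $M$ which is trivial on every horizontal curve.
Then
$$\ch_2(E)\cdot H\leq 0,$$
and equality holds only if $E$ is trivial.
\end{proposition}

We use two standard results about slope stability with respect to
an ample class $H$ on a smooth complex projective threefold.

(a) If $F$ is a semistable torsion-free sheaf of rank $r$, then
$2\ch_2(F)\cdot H\leq c_1(F)^2\cdot H/r$. This is Bogomolov's inequality
(\cite{HL}, Theorem 7.3.1).

(b) A semistable vector bundle with $c_1\cdot H^2=0$ and $\ch_2\cdot H=0$
is an iterated extension of unitary flat bundles. This combines
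Simpson's theorem (\cite{Simpson}, Theorem 2) with that of
Uhlenbeck and Yau \cite{UY}.

{\bf Proof. }Let $h$ be the pullback to $M$ of the hyperplane class. The
classes $h,G_1,\ldots,G_6$ form a basis of $\Pic M$, and
$$h^3=5,\qquad h^2\cdot G_j=0,\qquad h\cdot G_j^2=-1.$$
If $C_j$ is a horizontal curve in $G_j$, then $h\cdot C_j=1$ and
$G_j\cdot C_j=-1$. Put $H=h-\epsilon\sum G_j$, which is ample for small
rational $\epsilon>0$. Define linear forms on $\Pic M\otimes\R$ by
$$u(\xi)=\frac{1}{5}\,\xi\cdot H^2,\qquad e_j(\xi)=-\xi\cdot C_j.$$

Suppose for a moment that $\epsilon=0$. For $\xi=dh+\sum n_jG_j$ we then have
$u=d$ and $e_j=n_j-d$. So $u,e_1,\ldots,e_6$ are coordinates, and
$$\xi^2\cdot H=5u^2-\sum_{j=1}^6(u+e_j)^2
=-u^2-2u\sum_j e_j-\sum_j e_j^2.$$
By continuity, we can fix a small rational $\epsilon>0$ such that
$H$ is ample, $u,e_1,\ldots,e_6$ are still coordinates, and
\begin{equation}
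\label{form}
\xi^2\cdot H=-N(\xi)-u(\xi)\sum_j b_je_j(\xi),
\end{equation}
where each $b_j$ is positive and $N$ is a positive definite quadratic form
on $\Pic M\otimes\R$. This choice does not depend on $E$.

Let $0=E_0\subset E_1\subset\cdots\subset E_s=E$ be the Harder-Narasimhan
filtration with respect to $H$. Let $r_i$ be the rank of $E_i/E_{i-1}$ and
$\xi_i$ its first Chern class. The numbers $\mu_i=u(\xi_i)/r_i$ are
strictly decreasing.

We claim that $e_j(c_1(E_i))\geq 0$ for all $i$ and $j$. Since $E/E_i$ is
torsion-free, $E_i$ is a subbundle of $E$ outside a subset of codimension at
least 2. Hence, if $k$ is the rank of $E_i$, the map from the line bundle
$\det E_i$ to $\Lambda^kE$ does not vanish identically on $G_j$. It is
therefore nonzero on some horizontal curve in $G_j$. The bundle $\Lambda^kE$
is trivial on that curve, so $\det E_i$ has degree at most 0 there.
This proves the claim. We also have $e_j(c_1(E))=0$. Summation by parts
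now gives
$$\sum_{i=1}^s\mu_i\,e_j(\xi_i)
=\sum_{i=1}^{s-1}(\mu_i-\mu_{i+1})\,e_j(c_1(E_i))\geq 0.$$

Apply (a) to each $E_i/E_{i-1}$ and use (\ref{form}):
\begin{align*}
2\ch_2(E)\cdot H&\leq \sum_i \frac{\xi_i^2\cdot H}{r_i}\\
&=-\sum_i\frac{N(\xi_i)}{r_i}-\sum_jb_j\sum_i\mu_i\,e_j(\xi_i)\\
&\leq -\sum_i\frac{N(\xi_i)}{r_i}.
\end{align*}
This proves the inequality. If $\ch_2(E)\cdot H=0$, then every $\xi_i$
is zero. Since the $\mu_i$ are distinct, $E$ is semistable, and $c_1(E)=0$.
By (b), $E$ is an iterated extension of flat bundles. These are trivial
because $M$ is simply connected, and the extensions split because
$H^1(M,O_M)=0$. \qed

\section{Chern classes on a symmetric square}
\label{square}

The rational cohomology of a symmetric square consists of all the symmetric
classes on the product. The Chern classes of holomorphic bundles are much
more restricted. The reason is that a symmetric function has derivative zero
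along the diagonal in the directions $(v,-v)$.

By the K\"unneth formula and the Hodge decomposition, we can define a linear map
$$\delta:H^*(M\times M,\C)\arrow H^*(M,\C)$$
by $\delta(a\otimes b)=(-1)^p\,a\cup b$ for $b\in H^{p,q}(M)$.
The next lemma holds for any smooth projective variety $M$.

\begin{lemma}
\label{relation}
Let $\varphi$ be a holomorphic map from $M\times M$ to a complex space $T$
such that $\varphi(y,y')=\varphi(y',y)$ for all $y$ and $y'$. Let $E$ be a
holomorphic vector bundle on $T$. Then $\delta(\ch_k(\varphi^*E))=0$ for all
$k>0$.
\end{lemma}

{\bf Proof. }Let $\Delta:M\arrow M\times M$ be the diagonal, and consider
the map of vector bundles
$$\theta:\Delta^*\Omega^1_{M\times M}=\Omega^1_M\oplus\Omega^1_M\arrow\Omega^1_M,
\qquad (\omega_1,\omega_2)\mapsto\omega_1-\omega_2.$$
Restriction to the diagonal, followed by the exterior powers of $\theta$,
gives a ring homomorphism
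$$\bigoplus_{p,q} H^q(M\times M,\Omega^p)\arrow\bigoplus_{p,q} H^q(M,\Omega^p).$$
On classes in $H^q(M,\Omega^p)$ pulled back from the first factor it is the
identity, and on those pulled back from the second factor it is
multiplication by $(-1)^p$. So this homomorphism is $\delta$.

Put $F=\varphi^*E$. The Atiyah class of $F$, in
$H^1(M\times M,\End F\otimes\Omega^1)$, is represented by the
cocycle $g_{\alpha\beta}^{-1}\,dg_{\alpha\beta}$, where the $g_{\alpha\beta}$
are transition matrices for $F$. The class $\ch_k(F)$ is a nonzero constant
times the trace of the $k$th power of the Atiyah class, viewed in
$H^k(\Omega^k)=H^{k,k}$ \cite{Atiyah}. Choose the transition matrices to be
pulled back from $T$. Their entries are then symmetric functions, so their
differentials along the diagonal are killed by $\theta$. Hence the Atiyah
class maps to zero in $H^1(M,\End \Delta^*F\otimes\Omega^1_M)$.
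Taking powers and traces, we get $\delta(\ch_k(F))=0$. \qed

For example, let $L$ be a line bundle on $M$ with first Chern class $c$.
Then $L\boxtimes L$ descends to $\Sym^2M$, and the case $k=2$ of the lemma
reads $c^2/2-c^2+c^2/2=0$. Here the outer terms are cancelled by the
component in $H^2\otimes H^2$. The following proposition describes what
happens when that component is absent.

\begin{proposition}
\label{trivial}
Let $S^0$ be a smooth separated algebraic space of finite type over $\C$ with
$H^2(S^0,\Q)=0$. Let $f:M\arrow S^0$ be a morphism which is constant on
every horizontal curve. Fix a point $y_0\in M$ and define
$$g:M\arrow\Sym^2S^0,\qquad g(y)=f(y)+f(y_0).$$
Then $g^*E$ is trivial for every holomorphic vector bundle $E$ on $\Sym^2S^0$.
\end{proposition}

{\bf Proof. }Let $\varphi(y,y')=f(y)+f(y')$. The class $\ch_2(\varphi^*E)$
is pulled back from $H^4(S^0\times S^0,\Q)$ by $f\times f$. Its K\"unneth
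component in $H^2(M)\otimes H^2(M)$ is zero because $H^2(S^0,\Q)=0$.
Its components in $H^1(M)\otimes H^3(M)$ and $H^3(M)\otimes H^1(M)$ are zero
because $H^1(M,\Q)=0$. Since the class is symmetric, it follows that
$$\ch_2(\varphi^*E)=\gamma\otimes 1+1\otimes\gamma.$$
Restricting to $M\times\{y_0\}$ shows that $\gamma=\ch_2(g^*E)$. In
particular $\gamma$ has type $(2,2)$, and Lemma \ref{relation} gives
$$0=\delta(\gamma\otimes 1+1\otimes\gamma)=2\gamma.$$
The bundle $g^*E$ is algebraic by GAGA, and it is trivial on every horizontal
curve because $g$ is constant on these curves. By Proposition \ref{rigid},
it is trivial. \qed

\section{From the flopped quintic to a space with no second cohomology}
\label{space}

It remains to find a space to which Proposition \ref{trivial} applies
in a nontrivial way.

\begin{proposition}
\label{construct}
There is a smooth separated connected algebraic space $S^0$ of finite type
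over $\C$, of dimension $11$, with $H^2(S^0,\Q)=0$, and a nonconstant morphism
$f:M\arrow S^0$ which is constant on every horizontal curve. Moreover,
some class in $H^2(S^0,\Z/2)$ has nonzero pullback to a vertical curve.
\end{proposition}

We will obtain $S^0$ as a free quotient by the group $O(2)=G_m\rtimes\Z/2$,
whose classifying space has no rational cohomology in degree 2. First we
write $Y^+$ as a quotient by $G_m$.

The divisors $G_j$ have ample conormal bundles, so they can be contracted
to points in the category of algebraic spaces (\cite{Artincontract},
section 6). The result is a normal proper algebraic space $Z$ with six ordinary
double points, of which $Y$ is a small resolution. Grade the ring
$R=\C[a_1,a_2,b_1,b_2]$ by $\deg a_i=1$ and $\deg b_i=-1$. This corresponds
to the action $t(a,b)=(ta,t^{-1}b)$ of $G_m$ on $A^4$. By Artin approximation
(\cite{Artinapprox}, 2.6), each node of $Z$ has an etale neighborhood
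in common with the vertex of the quadric cone $K=\Spec R_0$. The two small
resolutions of $K$ are $\{a\neq 0\}/G_m$ and $\{b\neq 0\}/G_m$. We name the
coordinates so that $Y$ corresponds to the first.

\begin{lemma}
\label{cox}
There is a smooth connected algebraic space $W$ of dimension $4$, with an
action of $G_m$ and an invariant affine morphism $\pi:W\arrow Z$ of finite type,
such that:

(1) $\pi$ is a principal $G_m$-bundle over the smooth locus of $Z$;

(2) over an etale neighborhood of each node, $\pi$ is equivariantly
isomorphic to the pullback of $A^4\arrow K$;

(3) $H^1(W,\Q)=H^2(W,\Q)=0$.
\end{lemma}

{\bf Proof. }The smooth locus of $Z$ is $Y-\bigcup\ell_j$. Let $\iota$ be
its inclusion in $Z$, and set
$$W=\Spec_Z\bigoplus_{i\in\Z}\iota_*O(i).$$
Then (1) is clear. The divisor class group of the henselization of $Z$ at
a node is $\Z$, the isomorphism being given by the degree on the exceptional
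curve of $Y\arrow Z$. The reflexive sheaves $\iota_*O(1)$ and $R_1$ both have
degree 1, so they are isomorphic on some etale neighborhood of the node.
Since $R_i$ is the $i$th reflexive power of $R_1$, this proves (2).
It follows that $W$ is smooth, connected, and of finite type.

Removing a closed subset of complex codimension at least 2 from a manifold
does not change $H^1$ or $H^2$. The fibers of $\pi$ over the nodes have
codimension 2 in $W$. Their complement is the punctured affine cone over $Y$
with the cones over the six lines removed. So $W$ has the same $H^1$ and $H^2$
as the punctured cone over $Y$. These groups vanish rationally by the Gysin
sequence, since $H^1(Y,\Q)=0$ and $H^2(Y,\Q)$ is spanned by the hyperplane
class. \qed

The group $G_m$ has six fixed points $w_1,\ldots,w_6$ in $W$ and acts freely
elsewhere. Let $W^+\subset W$ be the open set of points $w$ for which
$\lim_{t\arrow 0}tw$ does not exist. In the local model it is $\{b\neq 0\}$.
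So $W^+/G_m$ is the flop $Y^+$. Since $M$ is the blow-up of $Z$ at the nodes,
it maps to both small resolutions. The morphism $M\arrow Y^+$ contracts the
horizontal curves. It sends each vertical curve isomorphically onto a curve
$\{a=0,\,b\neq 0\}/G_m=\P^1$, over which the $G_m$-bundle $W^+$ is
$A^2-0$. Thus the pullback of $W^+$ to $M$ corresponds to a line bundle $L$
of degree $\pm 1$ on every vertical curve.

{\bf Proof of Proposition \ref{construct}. }Let $Q\subset A^5$ be the smooth
quadric
$$x_1y_1+x_2y_2+z^2=1,$$
which is homotopy equivalent to the 4-sphere. Put $P=Q\times W\times W$.
This is a smooth connected algebraic space of dimension 12, and
$H^1(P,\Q)=H^2(P,\Q)=0$. Define an action of $G_m$ and an involution $\sigma$
on $P$ by
\begin{align*}
t\,(x,y,z;\,w,w')&=(tx,t^{-1}y,z;\,tw,t^{-1}w'),\\
\sigma(x,y,z;\,w,w')&=(y,x,-z;\,w',w).
\end{align*}
Since $\sigma t\sigma=t^{-1}$, together they give an action of $O(2)$.

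The morphism $P\arrow Z\times Z$ is affine and $G_m$-invariant. So
$P=\Spec\bigoplus B_i$ for a graded quasi-coherent algebra on $Z\times Z$,
where $B_i$ consists of the functions $\psi$ with $\psi(tp)=t^i\psi(p)$.
Let $P_0$ be the set of points $p$ such that $tp$ has a limit
as $t\arrow 0$. It is the common zero set of the $B_i$ with $i<0$. Define
$P_\infty$ in the same way using $t\arrow\infty$. Both are closed subsets of
dimension 6, they are exchanged by $\sigma$, and they lie in $\{z=\pm 1\}$.
Also let
$$D=\{z=0,\ \pi(w)=\pi(w')\},$$
a closed subset of dimension 8. We set
$$U=P-\big((P_0\cap\{z=1\})\cup(P_\infty\cap\{z=-1\})\cup D\big).$$
This open subspace is preserved by $O(2)$.

The action of $O(2)$ on $U$ is free. Indeed, on each of the three factors of
$P$ the stabilizers in $G_m$ are either trivial or all of $G_m$, and the
$G_m$-fixed points of $P$ lie in $P_0\cap P_\infty$, which does not meet $U$.
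An element of $O(2)-G_m$ changes the sign of $z$ and exchanges $\pi(w)$ with
$\pi(w')$, so its fixed points lie in $D$. Therefore
$$\widetilde{S}=U/G_m\qquad\text{and}\qquad S^0=U/O(2)=\widetilde{S}/\sigma$$
are smooth connected algebraic spaces of dimension 11.

Next we check that they are separated. The quotient $(P-P_0)/G_m$ is
$\Proj\bigoplus_{i\geq 0}B_{-i}$ over $Z\times Z$, so it is separated.
Likewise $(P-P_\infty)/G_m$ is separated. The function $z$ descends to a
morphism $\widetilde{S}\arrow A^1$. The part of $\widetilde{S}$ where
$z\neq -1$ is open in $(P-P_0)/G_m$, and the part where $z\neq 1$ is open in
$(P-P_\infty)/G_m$. Separatedness of a morphism is local on the target,
so $\widetilde{S}\arrow A^1$ is separated. Hence $\widetilde{S}$ is separated,
and so is its quotient $S^0$ by a finite group.

Since $P-U$ has codimension at least 2, we have $H^2(U,\Q)=0$. By the Gysin
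sequence, $H^2(\widetilde{S},\Q)$ is spanned by the first Chern class of the
$G_m$-bundle $U\arrow\widetilde{S}$. The involution $\sigma$ changes the sign
of that class, because $\sigma t\sigma=t^{-1}$. Thus
$$H^2(S^0,\Q)=H^2(\widetilde{S},\Q)^{\sigma}=0.$$

Now consider the morphism
$$W^+\arrow P,\qquad w\mapsto(0,0,1;\,w,w_1).$$
It is $G_m$-equivariant, because $(0,0,1)\in Q$ and $w_1\in W$ are fixed points.
Its image lies in $\{z=1\}$, and it misses $P_0$ by the definition of $W^+$.
So it maps into $U$, and we get a morphism
$$f:M\arrow Y^+=W^+/G_m\arrow S^0.$$
This is constant on every horizontal curve. It is not constant on $M$, because
its composition with the natural map $S^0\arrow\Sym^2Z$ sends a point of $M$
to the sum of its image in $Z$ and the node $\pi(w_1)$.

Finally, the pullback by $f$ of the principal $O(2)$-bundle $U\arrow S^0$ is
induced from the $G_m$-bundle of $L$. The complex group $O(2)$ is homotopy
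equivalent to the compact one, so $U\arrow S^0$ has a second Stiefel-Whitney
class in $H^2(S^0,\Z/2)$. Its pullback to $M$ is $c_1(L)$ modulo 2, which is
nonzero on a vertical curve. \qed

The standard representation of $O(2)$ gives a rank 2 vector bundle $V$ on
$S^0$ with $f^*V=L\oplus L^{-1}$. This is the bundle mentioned in Remark (1)
of the introduction.

\section{Proof of Theorem \ref{main}}

Take $S^0$ and $f$ from Proposition \ref{construct}. By Nagata
compactification for algebraic spaces \cite{CLO}, $S^0$ is a dense open
subspace of a proper algebraic space, which we may take to be reduced.
Resolution of singularities in characteristic zero commutes with etale
morphisms and does not change the smooth locus (\cite{Kollarres}, Chapter 3).
So $S^0$ is a dense open subspace of a smooth proper algebraic space $S$.
The quotient $X=\Sym^2S$ exists as a proper algebraic space \cite{KM},
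and $X^0=\Sym^2S^0$ is a dense open subspace of it.

Fix $y_0\in M$, and let $g:M\arrow X^0\subset X$ be the morphism
$y\mapsto f(y)+f(y_0)$. By Proposition \ref{trivial}, every holomorphic
vector bundle on $X$ pulls back to a trivial bundle on $M$. Since $M$ is
proper and connected, every map of vector bundles on $X$ pulls back to a
constant matrix. Choose $y_1\in M$ with $f(y_1)\neq f(y_0)$, and put
$x=g(y_1)$. Then $x$ is a smooth point of $X$, and $x\neq g(y_0)$.

To prove (1), suppose that a vector bundle $E$ maps onto the ideal sheaf of
$x$. The resulting map $E\arrow O_X$ is zero on the fiber at $g(y_1)$ and
nonzero on the fiber at $g(y_0)$. This is impossible, since its pullback to
$M$ is constant.

To prove (2), suppose that the skyscraper sheaf at $x$ is quasi-isomorphic
to a bounded complex of vector bundles. The fiber of that complex is exact at
$g(y_0)$ and not exact at $g(y_1)$. But its pullback to $M$ is a complex of
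trivial bundles with constant differentials, which is again a contradiction.

To prove (3), let $\psi$ be a holomorphic map from $X$ to a complex manifold
$T$. Then $g^*\psi^*\Omega^1_T$ is trivial. So the differential
$g^*\psi^*\Omega^1_T\arrow\Omega^1_M$ is given by holomorphic 1-forms on $M$.
These are zero, since $M$ is projective and simply connected. Thus
$\psi\circ g$ is constant, and $\psi$ takes the same value at the distinct
points $g(y_0)$ and $g(y_1)$. \qed

\section{The Brauer group: proof of Theorem \ref{brauer}}

By Proposition \ref{construct}, there is a class in $H^2(S^0,\Z/2)$ whose
pullback to some vertical curve $C\cong\P^1$ in $M$ is nonzero. Represent it
by a continuous map $\kappa$ from $S^0$ to an Eilenberg-MacLane space
$K(\Z/2,2)$, chosen to be a topological abelian group. The map
$(s,s')\mapsto\kappa(s)+\kappa(s')$ factors through $X^0=\Sym^2S^0$.
By the comparison theorem for etale cohomology, it defines a class
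$$\beta\in H^2(X^0,\Z/2)=H^2_{\text{et}}(X^0,\mu_2).$$
The pullback $g^*\beta$ is represented by a translate of $\kappa\circ f$, so
it is nonzero on $C$.

Let $\G\arrow X^0$ be the $\mu_2$-gerbe with class $\beta$. It is a separated
Deligne-Mumford stack. Call a vector bundle on $\G$ {\it odd} if the nontrivial
element of $\mu_2$ acts on it by $-1$.

\begin{lemma}
\label{odd}
There is no odd vector bundle of positive rank on $\G$.
\end{lemma}

{\bf Proof. }Let $E$ be such a bundle. Then $E\otimes E$ descends to $X^0$.
By Proposition \ref{trivial}, its pullback to $C$ is trivial.

On the other hand, the pullback of $\G$ to $C$ represents the unique nonzero
class in $H^2(\P^1,\mu_2)$. So it is the gerbe of square roots of $O(1)$, and
it carries an odd line bundle $J$ with $J^{\otimes 2}=O(1)$. The pullback of
$E$ is the tensor product of $J$ with a vector bundle $\bigoplus_i O(n_i)$ on
$\P^1$. Hence the pullback of $E\otimes E$ has the direct summand $O(2n_1+1)$,
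which has odd degree. This is a contradiction. \qed

Let $\alpha$ be the image of $\beta$ in $H^2_{\text{et}}(X^0,G_m)$, so that
$2\alpha=0$. We finish by the argument of \cite{EHKV}, section 3. Suppose
that $\alpha$ is the class of an Azumaya algebra. The $G_m$-gerbe with class
$\alpha$ is then the gerbe of ways of writing that algebra as the
endomorphism algebra of a vector bundle. It carries a tautological vector
bundle of positive rank on which $G_m$ acts by scalars. Pulling this back to
$\G$ gives an odd bundle, contrary to Lemma \ref{odd}. So $\alpha$ is not
the class of an Azumaya algebra. In particular it is nonzero, and has order 2.

Finally, suppose that $\G$ is the quotient stack of an algebraic space by a
linear algebraic group. A faithful representation of the group gives a vector
bundle on $\G$ on whose fibers the stabilizer groups act faithfully. Its odd
summand has positive rank, contrary to Lemma \ref{odd}. Theorem \ref{brauer}
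is proved. \qed

\end{document}
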